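\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\newcommand{\ls}{\leqslant}
\newcommand{\gs}{\geqslant}
\newcommand{\R}{\mathbb R}
\newcommand{\Rn}{\mathbb R^n}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hn}{\mathcal H^{n-1}}
\newcommand{\D}{\mathcal D}
\newcommand{\PP}{\mathcal P}
\DeclareMathOperator{\per}{Per}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\dist}{dist}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{defi}{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\title{Sharp stability for area-minimizing boundaries\\ with singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
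\maketitle

\begin{abstract}
We prove that every area-minimizing boundary in $\Rn$ is quadratically stable in the interior of its domain: the excess perimeter of a competitor controls the square of the volume by which it differs from the minimizer. Nothing is assumed on the singular set, and the constant does not depend on the minimizer. Such inequalities were known for smooth hypersurfaces and for cones. The proof rests on a Harnack inequality for the volume between two nested solutions of prescribed mean curvature problems.
\end{abstract}

\section{Introduction}
This paper is about the stability of the Plateau problem in codimension one. Let $n\gs2$ and let $E\subset\Rn$ minimize the perimeter in a ball $B_{2R}$. We ask whether
\begin{equation}\label{main}
\per(F;B_{2R})-\per(E;B_{2R})\gs c\,\frac{|E\Delta F|^2}{R^{n+1}}
\qquad\text{whenever }E\Delta F\subset B_R .
\end{equation}
The exponent $2$ is the best possible. Indeed, pushing a smooth piece of $\partial E$ by an amount $t$ sweeps a volume of order $t$ and costs $O(t^2)$ in perimeter.

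The systematic study of such inequalities was started by De Philippis and Maggi \cite{DPM}. They showed that a \emph{smooth} uniquely minimizing hypersurface with boundary is quadratically stable exactly when its second variation is positive. Inauen and Marchese \cite{IM} treated smooth submanifolds of any codimension, building on White \cite{White}. These proofs write nearby almost minimizers as graphs over the given one, which cannot be done near the singular points that occur for $n\gs8$.

The known results in the singular case concern cones. Inequality \eqref{main} was proved for most Lawson cones in \cite{DPM} and for the remaining ones by Liu \cite{Liu}. Very recently, Niu proved it for minimizing cones with an isolated singularity \cite{Niu1}, and then obtained a quadratic inequality for all minimizing hypercones \cite{Niu2}. Niu's argument uses the foliation of each side of the cone by the dilations of a smooth minimizer \cite{HS,Wang}. To our knowledge, the case of a general singular minimizer has remained open.

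\medskip
We prove that \emph{\eqref{main} holds for every minimizer, with a constant depending only on $n$}.

Our approach comes from Mercier's work on the continuity of total variation minimizers \cite[Section 6]{Mercier}. There, union and intersection arguments produce two nested solutions of an auxiliary prescribed mean curvature problem. They are compared by the method of Simon \cite{Simon}: their normalized gap converges to a positive Jacobi field, to which the inequality of Bombieri and Giusti \cite{BG} applies. In \cite{Simon,Mercier}, this shows that the gap cannot be too \emph{small} near the singular set. We use the same inequality in the other direction, and at all scales, to show that the gap cannot be too \emph{large} there. This replaces both the graph parametrization and the foliation.

The article is organized as follows.
\begin{itemize}
\item Section \ref{sectools} collects the classical results that we need.
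\item In Section \ref{secharnack}, we show that the volumes enclosed by two nested almost minimizers in neighboring balls are comparable, up to the difference of their mean curvatures.
\item In Section \ref{secint}, we prove \eqref{main} (Theorem \ref{thmmain}). The proof gives two more results. A set which is minimizing up to an error $\Psi$ is locally within $C\sqrt\Psi$ of a true minimizer (Theorem \ref{thmdev}). A minimizer under a volume constraint also minimizes, in small balls, the functional with a Lagrange multiplier, even at singular points (Theorem \ref{thmvol}).
\item In Section \ref{secdir}, competitors may reach the boundary of the domain. For the Plateau problems given by the level sets of a smooth function on the boundary of a uniformly convex domain, we obtain quadratic stability at almost every level (Theorem \ref{thmdir}).
\end{itemize}

\section{Tools and known results}\label{sectools}
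\subsection{Almost minimizers of the perimeter}
Every measurable set is identified with the set of its points of density one, and inclusions are understood up to negligible sets. We denote by $U_s$ the open $s$-neighborhood of $U$. We will often use the inequality
\begin{equation}\label{submod}
\per(E\cup F;\Omega)+\per(E\cap F;\Omega)\ls\per(E;\Omega)+\per(F;\Omega).
\end{equation}

\begin{defi}
Let $\Omega$ be open and $\Lambda\gs0$. A set $E$ with finite perimeter in $\Omega$ is $\Lambda$-minimal in $\Omega$ if
$$\per(E;\Omega)\ls\per(F;\Omega)+\Lambda|E\Delta F|\qquad\text{whenever }E\Delta F\Subset\Omega.$$
It is minimal if this holds with $\Lambda=0$. An entire minimizer is a set which is minimal in every ball.
\end{defi}

The complement of a $\Lambda$-minimal set is $\Lambda$-minimal, and $E/r$ is $\Lambda r$-minimal in $\Omega/r$. If $\Phi_t$ is the flow of $X\in\mathcal C^\infty_c(\Omega;\Rn)$ and $\nu$ is the outer normal, then $|E\Delta\Phi_t(E)|\ls|t|\int_{\partial^*E}|X\cdot\nu|+o(t)$. Hence a $\Lambda$-minimal set has a mean curvature $H_E$, with $|H_E|\ls\Lambda$, defined by
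\begin{equation}\label{firstvar}
\int_{\partial^*E}\dv_{\partial E}X\,d\Hn=\int_{\partial^*E}H_E\,X\cdot\nu\,d\Hn .
\end{equation}
For the same reason, $|H_E-H|\ls\kappa$ if $H,\kappa,\gamma$ are constants such that all compact perturbations $F$ satisfy
\begin{equation}\label{curvcrit}
\per(F;\Omega)-\per(E;\Omega)-H\int(1_F-1_E)\gs-\kappa|E\Delta F|-\gamma|E\Delta F|^2 .
\end{equation}
The next statement summarizes the regularity theory, see \cite[Chapters 21, 26 and 28]{Maggi}.

\begin{prop}\label{propreg}
\begin{enumerate}[i)]
\item If $E$ is minimal in $\Omega$, then $M=\partial E\cap\Omega$ is the union of a smooth minimal hypersurface $\reg M$ and of a relatively closed set $\sing M$ of dimension at most $n-8$. Moreover, $c(n)r^{n-1}\ls\Hn(M\cap B_r(x))\ls C(n)r^{n-1}$ if $x\in M$ and $B_r(x)\subset\Omega$.
\item Let $E_j$ be $\Lambda_j$-minimal in $\Omega$, with $\Lambda_j\to0$. A subsequence converges in $L^1_{\rm loc}(\Omega)$ to a set $E$ which is minimal in all relatively compact open subsets, and the boundaries converge locally in the Hausdorff sense.
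\item In the situation of ii), each regular point of $\partial E$ is the center of a cylinder in which, for $j$ large, $E$ and $E_j$ are the subgraphs of functions $e$ and $e_j$, with $|\nabla e|\ls\frac12$ and $e_j\to e$ in $\mathcal C^1$.
\end{enumerate}
\end{prop}

\begin{cor}\label{porous}
There is $\theta=\theta(n)\in(0,\frac14]$ with the following property. If $M$ is the boundary of an entire minimizer, $x\in M$ and $r>0$, then some $y\in M\cap B_{r/2}(x)$ satisfies $\overline B_{2\theta r}(y)\cap\sing M=\emptyset$.
\end{cor}
\begin{proof}
Otherwise, after rescaling, there are such boundaries $M_j\ni0$ for which every point of $M_j\cap B_{1/2}$ lies within $1/j$ of $\sing M_j$. A limit of $M_j$ has a regular point in $B_{1/2}$. In a fixed neighborhood of this point, $M_j$ is a $\mathcal C^1$ minimal graph for $j$ large, so it is smooth. This is a contradiction.
\end{proof}

\subsection{The theorems of Bombieri--Giusti and Simon}
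\begin{thm}[{\cite[Th. 6]{BG}}]\label{thmBG}
There are $\sigma(n)\in(0,1)$ and $C(n)$ such that the following holds. Let $M\ni0$ be the boundary of an entire minimizer, and let $v\gs0$ be $\mathcal C^1$ and weakly superharmonic on $\reg M\cap B_R$. Then
$$\int_{\reg M\cap B_{\sigma R}}v\,d\Hn\ls CR^{n-1}\inf_{\reg M\cap B_{\sigma R}}v.$$
\end{thm}
No condition is needed on $\sing M$. This set has zero capacity, so the inequality applies to $\min(v,k)$ and one lets $k\to\infty$; see the end of the proof in \cite{Simon} or in \cite[Section 6]{Mercier}. Applied to the characteristic function of a component, the theorem shows that $\reg M$ is connected. The strict comparison principle therefore takes the following form.

\begin{thm}[\cite{Simon}]\label{thmSimon}
If $E\subset F$ are entire minimizers and $\partial E\cap\partial F\neq\emptyset$, then $E=F$.
\end{thm}

\subsection{Two nested graphs}\label{secgraphs}
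Let $a(p)=p/\sqrt{1+|p|^2}$, so that the subgraph of $e$ has mean curvature $-\dv a(\nabla e)$. Let $e\ls f$ be $\mathcal C^1$ functions on a ball $B'_{2b}\subset\R^{n-1}$, with gradients bounded by $1$, whose mean curvatures differ by at most $\kappa$. Then $w=f-e$ is a weak solution of the uniformly elliptic equation
\begin{equation}\label{lineq}
\dv(A\nabla w)=k,\qquad |k|\ls\kappa,\qquad A=\int_0^1Da(\nabla e+t\nabla w)\,dt.
\end{equation}
It satisfies interior $H^1$ and H\"older estimates, together with the Harnack inequality
\begin{equation}\label{moser}
\sup_{B'_b}w\ls C(n)\Big(\inf_{B'_b}w+\kappa b^2\Big),
\end{equation}
see \cite[Th. 8.17, 8.18 and 8.24]{GT}. When the graph $M$ of $e$ is minimal, the linearization of the mean curvature is the Jacobi operator:
\begin{equation}\label{jacobi}
\dv\big(Da(\nabla e)\nabla w\big)=\Delta_Mv+|A_M|^2v,\qquad v=\frac{w}{\sqrt{1+|\nabla e|^2}},
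\end{equation}
where $A_M$ is the second fundamental form.

\section{A comparison result for nested sets}\label{secharnack}
In this section, we extend \eqref{moser} across the singular set, with heights replaced by volumes. We say that the curvatures of $E$ and $F$ are \emph{$\kappa$-close} in an open set if $|H_E(p)-H_F(q)|\ls\kappa$ for almost all $p\in\partial^*E$ and $q\in\partial^*F$ in this set.

\begin{thm}\label{thmharnack}
There is $L=L(n)\gs4$ with the following property. Let $E\subset F$ be $\Lambda$-minimal in $B_{Lr}(x)$, with $\Lambda r\ls1/L$ and with $\kappa$-close curvatures. If $x,y\in\partial E$ and $|x-y|<r$, then
$$|(F\setminus E)\cap B_r(x)|\ls2L\Big(|(F\setminus E)\cap B_{r/4}(y)|+\kappa r^{n+1}\Big).$$
The same holds if $x,y\in\partial F$ and $|x-y|<r$.
\end{thm}

\begin{rem}
As in \cite{Mercier}, only the difference of the curvatures enters the equation for the gap, and this is why the error is $\kappa$ rather than $\Lambda$. Simon's argument has also been iterated over scales to estimate the distance between disjoint minimizers, see \cite{Wang,CMS}.
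\end{rem}

A compactness argument controls the gap away from the singular set of the limit, but volume could still concentrate on this set. We will cover it with small balls in which the problem starts again, with data whose sum has been halved. Write $G=F\setminus E$ and, with $\theta$ given by Corollary \ref{porous},
$$h(x,r)=\inf_{y\in\partial E\cap B_r(x)}|G\cap B_{\theta r}(y)|+\kappa r^{n+1}\qquad(x\in\partial E).$$
This quantity scales like a volume.

\subsection{One step}
\begin{lem}\label{lemstep}
There is $L=L(n)\gs4$ such that the following holds. Let $E\subset F$ be $\frac1L$-minimal in $B_L$ with $\kappa$-close curvatures, $\kappa>0$, and let $0\in\partial E$. Then there are $\rho\in(0,\frac12]$, $N\gs0$ and $x_1,\dots,x_N\in\partial E\cap B_2$ such that
\begin{equation}\label{step}
\Big|G\cap B_1\setminus\bigcup_iB_\rho(x_i)\Big|\ls L\,h(0,1),\qquad
\sum_ih(x_i,\rho)\ls\frac12h(0,1),\qquad N\rho^n\ls\frac12 .
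\end{equation}
\end{lem}

\begin{proof}
Assume that for each integer $j\gs4$ there is a counterexample $E_j,F_j,\kappa_j$ with $L=j$. We use the notation $G_j$, $h_j(x,r)$ accordingly, and set $m_j=h_j(0,1)\gs\kappa_j>0$. Since the choice $N=0$ fails, $m_j\ls|B_1|/j$. Choose $p_j\in\partial E_j\cap B_1$ with
\begin{equation}\label{normal}
|G_j\cap B_\theta(p_j)|\ls2m_j.
\end{equation}
Along a subsequence, $E_j$ and $F_j$ converge to entire minimizers $E\subset F$, and $p_j\to p\in\partial E$. By \eqref{normal}, $E$ and $F$ agree in $B_\theta(p)$, so $E=F$ by Theorem \ref{thmSimon}. We set $M=\partial E$, which contains $0$, and
$$\mu_j=m_j^{-1}1_{G_j}\,dx .$$

\medskip\noindent\textbf{The measures $\mu_j$ are locally bounded in $\Rn\setminus\sing M$.}
A point outside $M$ has a neighborhood which does not meet $G_j$ for $j$ large. Around a point of $\reg M$, Proposition \ref{propreg} gives a cylinder, with base $B'_{2b}$, in which $G_j$ is the region between two graphs $e_j\ls f_j$. Both converge in $\mathcal C^1$ to the function $e$ describing $M$. The projection of $\mu_j$ on the base has density $w_j=(f_j-e_j)/m_j$. Since $\kappa_j\ls m_j$, \eqref{moser} gives
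\begin{equation}\label{moserj}
\sup_{B'_b}w_j\ls C\Big(\inf_{B'_b}w_j+b^2\Big).
\end{equation}
Consider the set of points of $\reg M$ having a neighborhood on which the masses of $\mu_j$ are bounded. It is open in $\reg M$, and it is closed by \eqref{moserj}. It contains $\reg M\cap B_\theta(p)\ne\emptyset$ by \eqref{normal}. As $\reg M$ is connected, the claim follows. Along a further subsequence, $\mu_j$ converges weakly-$*$ in $\Rn\setminus\sing M$ to a measure $\mu$ carried by $\reg M$. We extend $\mu$ by zero to $\sing M$.

\medskip\noindent\textbf{The limit has finite mass in $B_3$.}
In each of the above cylinders, a subsequence of $w_j$ converges locally uniformly and weakly in $H^1_{\rm loc}(B'_b)$ to some $w\gs0$. The coefficients in \eqref{lineq} converge uniformly, so $|\dv(Da(\nabla e)\nabla w)|\ls1$. In particular, $w\in W^{2,q}_{\rm loc}$ for all $q<\infty$. Hence $\mu=v\,\Hn|_{\reg M}$, where $v=w/\sqrt{1+|\nabla e|^2}$ is nonnegative and $\mathcal C^1$. By \eqref{jacobi}, $\Delta_Mv\ls1$. Since $\Delta_M|x|^2=2(n-1)$, the function
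$$v+\frac{R^2-|x|^2}{2(n-1)}$$
is nonnegative and superharmonic on $\reg M\cap B_R$. Theorem \ref{thmBG} with $R=3/\sigma$ gives $\mu(B_3)<\infty$.

\medskip\noindent\textbf{Choice of the balls.}
Let $Z=\sing M\cap\overline B_1$. For $\rho\ls\frac12$, let $z_1,\dots,z_N$ be a maximal family of points of $Z$ with mutual distances at least $\rho/2$ (so $N=0$ if $Z=\emptyset$). The balls $B_{\rho/2}(z_i)$ cover $Z$, and the overlap of the balls $B_\rho(z_i)$ is bounded in terms of $n$. The compact set $Z$ is negligible both for $\mu$ and for the Lebesgue measure, and these measures are finite on $B_3$. Thus $\mu(Z_\rho)+|Z_\rho|\to0$ as $\rho\to0$, and we can fix $\rho$ such that
$$\sum_i\mu(B_\rho(z_i))\ls\frac18,\qquad N\rho^n\ls\frac18 .$$
By Corollary \ref{porous}, there are $y_i\in M\cap B_{\rho/2}(z_i)$ such that $\overline B_{2\theta\rho}(y_i)\subset B_\rho(z_i)\setminus\sing M$. Choose $x_{ij},y_{ij}\in\partial E_j$ with $x_{ij}\to z_i$ and $y_{ij}\to y_i$. For $j$ large, $x_{ij}\in B_2$ and
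$$y_{ij}\in B_\rho(x_{ij}),\qquad B_{\theta\rho}(y_{ij})\subset B_{2\theta\rho}(y_i),\qquad B_{\rho/2}(z_i)\subset B_\rho(x_{ij}).$$
The first two properties give
$$\limsup_{j\to\infty}\frac1{m_j}\sum_ih_j(x_{ij},\rho)\ls\sum_i\mu\big(\overline B_{2\theta\rho}(y_i)\big)+N\rho^{n+1}\ls\frac14 .$$
By the third one, $B_1\setminus\bigcup_iB_\rho(x_{ij})$ lies in the compact set $\overline B_1\setminus\bigcup_iB_{\rho/2}(z_i)$. This set does not meet $\sing M$, so its $\mu_j$-measure is bounded, and is eventually less than $j$. The points $x_{ij}$ therefore satisfy \eqref{step} with $L=j$ for $j$ large, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thmharnack}}
The second assertion follows from the first by taking complements. We may assume that $x=0$, $r=1$ and, by approximation, $\kappa>0$. Each ball given by Lemma \ref{lemstep} satisfies $B_{L\rho}(x_i)\subset B_L$, so the rescaled lemma applies to it. Starting from $\mathcal B_0=\{B_1\}$, we obtain finite families $\mathcal B_k$ of balls centered on $\partial E$, where $\mathcal B_{k+1}$ collects the balls produced by the members of $\mathcal B_k$. Writing $h(B)=h(z,\rho)$ for $B=B_\rho(z)$, we have by induction
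$$\sum_{B\in\mathcal B_k}h(B)\ls2^{-k}h(0,1),\qquad\sum_{B\in\mathcal B_k}|B|\ls2^{-k}|B_1|,$$
and
$$|G\cap B_1|\ls L\sum_{l<k}\sum_{B\in\mathcal B_l}h(B)+\sum_{B\in\mathcal B_k}|G\cap B|\ls2L\,h(0,1)+2^{-k}|B_1| .$$
We let $k\to\infty$ and recall that $\theta\ls\frac14$.\qed

\subsection{From a ball to a domain}
\begin{cor}\label{corchain}
Let $U\subset B_1$ be open and $0<s\ls1$. Let $E\subset F$ be $\frac14$-minimal in $U_s$, with $\kappa$-close curvatures. Then, for some $C_1=C_1(n,s)\gs1$,
$$|(F\setminus E)\cap U|\ls C_1\big(|(F\setminus E)\cap(U_s\setminus U)|+\kappa\big).$$
\end{cor}
\begin{proof}
Let $r=s/(L+3)$ and $m=|G\cap(U_s\setminus U)|+\kappa$. Constants depend only on $n$ and $s$. We first show that
\begin{equation}\label{chain}
|G\cap B_r(x)|\ls Cm\qquad\text{for all }x\in(\partial E\cup\partial F)\cap U_r .
\end{equation}
Say $x\in\partial E$. Let $\Sigma$ be the set of points which can be reached from $x$ by a finite chain in $\partial E\cap U_r$ with steps shorter than $r$. Assume that $\Sigma$ is at distance at least $r$ from $\partial E\setminus U_r$. Then it is at distance at least $r$ from $\partial E\setminus\Sigma$, and we can use in \eqref{firstvar} a field equal to $X(z)=z$ near $\Sigma$ and to zero near the rest of $\partial E$. Since $\Sigma\subset B_2$ and $\Hn(\Sigma\cap\partial^*E)>0$, this gives $n-1\ls\frac12$, which is false.

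So there is a chain $x=x_0,\dots,x_k$ in $\partial E$, with steps shorter than $r$, whose only point outside $U_r$ is $x_k$. In a shortest such chain, points with nonconsecutive indices are at distance at least $r$, so $k\ls C$. Theorem \ref{thmharnack} gives
$$|G\cap B_r(x_i)|\ls2L\big(|G\cap B_r(x_{i+1})|+\kappa\big)\qquad(0\ls i<k).$$
Since $B_r(x_k)\subset U_s\setminus U$, \eqref{chain} follows.

Now cover $U$ with at most $C$ balls of radius $r/2$ centered in $U$, and let $B$ be one of them. It is enough to show that $|G\cap B|\ls Cm$. If $B$ meets $\partial E\cup\partial F$, this follows from \eqref{chain}. If not, $B$ is either disjoint from $G$ or contained in $G$. In the latter case, translate $B$ in a fixed direction until its center leaves $U_{r/2}$ or its closure meets $\partial E\cup\partial F$. The final ball is still contained in $G$. It lies either in $U_s\setminus U$ or in one of the balls of \eqref{chain}. In both cases, $|B|\ls Cm$.
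\end{proof}

\section{Interior stability}\label{secint}
We come to our main result. Inequality \eqref{main} is the case $U=B_R$, $\Omega=B_{2R}$.

\begin{thm}\label{thmmain}
Let $E$ be minimal in an open set $\Omega\subset\Rn$. Let $U$ be an open subset of a ball of radius $R$, and assume that $U_{\delta R}\subset\Omega$ for some $\delta\in(0,1]$. Then every $F$ with $E\Delta F\subset U$ satisfies
$$\per(F;\Omega)-\per(E;\Omega)\gs c(n,\delta)\,\frac{|E\Delta F|^2}{R^{n+1}},$$
where $c(n,\delta)>0$.
\end{thm}

\begin{rem}
Some room between $U$ and $\partial\Omega$ is necessary, since two different minimizers can have the same boundary values. The constant comes from a compactness argument and, unlike those of \cite{DPM,Liu} for Lawson cones, it is not explicit.
\end{rem}

We replace the competitor by the solution of a penalized problem, as in \cite{White} and in the selection principle of Cicalese and Leonardi \cite{CL}. The prescribed curvature pushes this solution away from $E$ in $U$, and pulls it back much more strongly outside $U$. Corollary \ref{corchain} then forces it to stay close to $E$.

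\subsection{An auxiliary prescribed curvature problem}
We allow error terms, in view of the next two subsections. Given $E$ with finite perimeter in $\Omega$ and $H\in\R$, we set
$$\D(F)=\per(F;\Omega)-\per(E;\Omega)-H\int(1_F-1_E)\qquad(E\Delta F\Subset\Omega).$$
By \eqref{submod},
\begin{equation}\label{subD}
\D(F\cup E)+\D(F\cap E)\ls\D(F).
\end{equation}

\begin{prop}\label{propkey}
For $0<s\ls1$ there are positive constants $\eps$ and $C_2$, depending only on $n$ and $s$, with the following property. Let $U\subset B_1$ be open with $U_s\Subset\Omega$, and let $\lambda>0$, $\gamma\gs0$, $|H|+\gamma\ls\eps$. Assume that
\begin{equation}\label{hyp}
\D(F)\gs-\lambda|E\Delta F|-\gamma|E\Delta F|^2\qquad\text{whenever }E\Delta F\subset U_s .
\end{equation}
Then
\begin{equation}\label{concl}
\D(F)\gs\lambda|E\Delta F|-\gamma|E\Delta F|^2-C_2\lambda^2\qquad\text{whenever }E\Delta F\subset U .
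\end{equation}
\end{prop}

\begin{proof}
Let $K=4C_1+1$, with $C_1$ given by Corollary \ref{corchain}. Fix $\eps$ such that
$$(K+2+4|B_2|)\,\eps\ls\tfrac14,\qquad4C_1\eps\ls\tfrac14 .$$
If $\lambda\gs\eps$, then \eqref{concl} follows from \eqref{hyp} as soon as $C_2\gs2|B_1|/\eps$. So we assume $\lambda<\eps$. Let $g=\lambda$ in $U$ and $g=-K\lambda$ elsewhere. By the direct method, the functional
$$J(W)=\D(W)+\gamma|W\setminus E|^2-\int_{W\setminus E}g$$
has a minimizer $W$ among the sets such that $E\subset W\subset E\cup U_s$. We write
$$\alpha=|(W\setminus E)\cap U|,\qquad\beta=|(W\setminus E)\setminus U|.$$
By \eqref{hyp},
\begin{equation}\label{Jlow}
0=J(E)\gs J(W)\gs-2\lambda\alpha+(K-1)\lambda\beta .
\end{equation}
In particular, $C_1\beta\ls\alpha/2$.

Next, we remove the constraint $W\supset E$. Let $W'\Delta W\Subset U_s$ and $\tau=|W'\Delta W|$. The set $W'\cup E$ is admissible and differs from $W$ by a volume at most $\tau$, so
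$$\D(W)\ls\D(W'\cup E)+K\lambda\tau+\gamma\big(2(\alpha+\beta)\tau+\tau^2\big).$$
Since $E\setminus W'\subset W\setminus W'$, \eqref{subD} and \eqref{hyp} give
$$\D(W'\cup E)\ls\D(W')-\D(W'\cap E)\ls\D(W')+\lambda\tau+\gamma\tau^2 .$$
Altogether,
\begin{equation}\label{Wmin}
\D(W')-\D(W)\gs-\big((K+1)\lambda+2\gamma(\alpha+\beta)\big)\tau-2\gamma\tau^2 .
\end{equation}
All these volumes are at most $|B_2|$. By the choice of $\eps$, \eqref{hyp} and \eqref{Wmin} show that $E$ and $W$ are $\frac14$-minimal in $U_s$. Both inequalities have the form \eqref{curvcrit}, so
$$|H_E-H|\ls\lambda,\qquad|H_W-H|\ls(K+1)\lambda+2\gamma(\alpha+\beta)\qquad\text{in }U_s.$$
We apply Corollary \ref{corchain} to $E\subset W$. As $\beta\ls\alpha$, we get
$$\alpha\ls C_1\big(\beta+(K+2)\lambda+4\gamma\alpha\big)\ls\tfrac34\alpha+C_1(K+2)\lambda .$$
Thus $\alpha\ls4C_1(K+2)\lambda$, and \eqref{Jlow} yields $J(W)\gs-C\lambda^2$ with $C=8C_1(K+2)$.

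Finally, let $E\Delta F\subset U$. The inequality $J(F\cup E)\gs J(W)$ implies
$$\D(F\cup E)\gs\lambda|F\setminus E|-\gamma|F\setminus E|^2-C\lambda^2 .$$
The same argument for the complements, with $-H$ in place of $H$, gives
$$\D(F\cap E)\gs\lambda|E\setminus F|-\gamma|E\setminus F|^2-C\lambda^2 .$$
We add these two inequalities and use \eqref{subD}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmmain}]
After a translation and a dilation, $R=1$ and $U\subset B_1$. We take $s=\delta/2$ and $H=\gamma=0$. Then \eqref{hyp} holds for every $\lambda>0$. If $|E\Delta F|>0$, the choice $\lambda=|E\Delta F|/(2C_2)$ in \eqref{concl} gives $\D(F)\gs|E\Delta F|^2/(4C_2)$.
\end{proof}

\subsection{Distance to the class of minimizers}
In the next statement, no minimizer is given in advance. The deviation from minimality of a set $F$ is
$$\Psi(F;\Omega)=\per(F;\Omega)-\inf\{\per(W;\Omega)\mid W\Delta F\Subset\Omega\}.$$
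By compactness, a set with small deviation is locally close to a minimizer. We obtain a rate.

\begin{thm}\label{thmdev}
For every $F$ with finite perimeter in $B_{2R}$, there is a set $E$, minimal in $B_R$, such that
$$|E\Delta F|^2\ls C(n)\,R^{n+1}\,\Psi(F;B_{2R}).$$
\end{thm}
\begin{proof}
We may assume that $R=1$ and $\lambda:=\Psi(F;B_2)^{1/2}>0$. As in Ekeland's variational principle, let $F'$ minimize $\per(W;B_2)+\lambda|W\Delta F|$ under the constraint $W\Delta F\subset B_{3/2}$. Then
$$\lambda|F'\Delta F|\ls\per(F;B_2)-\per(F';B_2)\ls\lambda^2,$$
and $F'$ is $\lambda$-minimal in $B_{3/2}$ by the triangle inequality. Let $E$ minimize $\per(W;B_2)$ under the constraint $W\Delta F'\subset B_1$. It is minimal in $B_1$. Proposition \ref{propkey}, applied to $F'$ with $U=B_1$, $s=\frac14$ and $H=\gamma=0$, gives
$$0\gs\per(E;B_2)-\per(F';B_2)\gs\lambda|E\Delta F'|-C_2\lambda^2 .$$
Hence $|E\Delta F|\ls(C_2+1)\lambda$.
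\end{proof}

\subsection{Volume constraints}
\begin{thm}\label{thmvol}
Let $E$ have finite perimeter in $\Omega$, and assume that $\per(E;\Omega)\ls\per(F;\Omega)$ whenever $E\Delta F\Subset\Omega$ and $|F\setminus E|=|E\setminus F|$. There is $H\in\R$ such that, for every $x\in\Omega$ and all sufficiently small $r$,
$$\per(F;\Omega)-\per(E;\Omega)-H\int(1_F-1_E)\gs c(n)\,\frac{|E\Delta F|^2}{r^{n+1}}\qquad\text{whenever }E\Delta F\subset B_r(x).$$
\end{thm}
In particular, $E$ has locally a variational constant mean curvature in the sense of \cite{Mercier}, including near its singular points.

\begin{proof}
If $\per(E;\Omega)=0$, we apply Theorem \ref{thmmain} and take $H=0$. Otherwise, \eqref{firstvar} holds with a constant $H_E=H$, by the Lagrange multiplier rule \cite[Th. 17.20]{Maggi}. Choose $X\in\mathcal C_c^\infty(\Omega\setminus\{x\};\Rn)$ with $\int_{\partial^*E}X\cdot\nu=1$. Its flow changes the volume of $E$ by $t+O(t^2)$ and its perimeter by $Ht+O(t^2)$. So there is $\gamma$ such that, for every small $m\in\R$, a modification of $E$ in the support of $X$ changes the volume by $-m$ and the perimeter by at most $-Hm+\gamma m^2$.

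Let $r$ be small and $E\Delta F\subset B_{2r}(x)$. We apply this modification to $F$, with $m=\int(1_F-1_E)$. The resulting set is an admissible competitor, so $\D(F)\gs-\gamma|E\Delta F|^2$. When $B_r(x)$ is rescaled to $B_1$, the constants $H$ and $\gamma$ become $rH$ and $r^{n+1}\gamma$. For $r$ small, Proposition \ref{propkey} therefore applies with $U=B_1$, $s=1$ and every $\lambda>0$. Optimizing in $\lambda$, we get for the rescaled sets
$$\D(F)\gs\Big(\frac1{4C_2}-r^{n+1}\gamma\Big)|E\Delta F|^2\gs\frac{|E\Delta F|^2}{8C_2}\qquad\text{whenever }E\Delta F\subset B_1,$$
provided $r$ is small enough.
\end{proof}

\section{Stability up to the boundary on convex domains}\label{secdir}
In this section, $\Omega$ is bounded, smooth and uniformly convex, and $g\in\mathcal C^\infty(\partial\Omega)$. The Plateau problem with boundary $\{g=t\}$ consists in minimizing
$$\PP_t(F)=\per(F;\Omega)+\int_{\partial\Omega}|1_F-1_{\{g>t\}}|\,d\Hn\qquad(F\subset\Omega),$$
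where $1_F$ stands for its inner trace. The total variation has a minimizer $u$ with boundary values $g$ which is Lipschitz on $\overline\Omega$, and for every $t$ the set $E_t=\{u>t\}\cap\Omega$ minimizes $\PP_t$. See \cite{Miranda,SWZ} and \cite[Sections 2 and 5]{Mercier}.

\begin{thm}\label{thmdir}
Let $t$ be a regular value of $g$ such that, for some $C_0>0$,
\begin{equation}\label{lip}
|E_s\Delta E_t|\ls C_0|s-t|\qquad\text{for all $s$ close to $t$.}
\end{equation}
Then there is $c_t>0$ such that
$$\PP_t(F)-\PP_t(E_t)\gs c_t\,|E_t\Delta F|^2\qquad\text{for all }F\subset\Omega .$$
In particular, this inequality holds for almost every $t$.
\end{thm}

The last assertion follows from Sard's theorem and from the differentiability almost everywhere of the monotone function $s\mapsto|E_s|$. To prove the first one, we show that near $\partial\Omega$ a penalized competitor is contained in a neighboring level set $E_s$, and we apply Theorem \ref{thmmain} to $E_s$. Here it matters that the constant in that theorem does not depend on the minimizer.

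\subsection{The penalized problem}
Write $E=E_t$ and $\Gamma=\{g=t\}$. If $\Gamma=\emptyset$, the result follows from the isoperimetric inequality, so we assume $\Gamma\neq\emptyset$. By \eqref{submod} and a pointwise inequality on $\partial\Omega$,
\begin{equation}\label{subP}
\PP_s(F\cup W)+\PP_t(F\cap W)\ls\PP_t(F)+\PP_s(W)\qquad(s\ls t).
\end{equation}
Taking $s=t$ and $W=E$, we see that it is enough to treat the cases $F\supset E$ and $F\subset E$. They are exchanged by changing the signs of $u$, $g$ and $t$, because $|\{u=t\}|=0$ by \eqref{lip}. We treat the first one.

For $\lambda\gs0$, let $F_\lambda$ be any minimizer of $\PP_t(F)-\lambda|F|$ among the sets $E\subset F\subset\Omega$, and let $V_\lambda=|F_\lambda\setminus E|$. We will show that
\begin{equation}\label{goal}
V_\lambda\ls C\lambda\qquad\text{for small }\lambda>0 .
\end{equation}
This gives $\PP_t(F)-\PP_t(E)\gs\lambda|F\setminus E|-C\lambda^2$ for all $F\supset E$. The theorem then follows by taking for $\lambda$ a small fixed multiple of $|F\setminus E|$.

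As in the proof of \eqref{Wmin}, $F_\lambda$ is $\lambda$-minimal in $\Omega$. Moreover, \eqref{subP} and the minimality of $E$ give, for $s<t$,
\begin{equation}\label{transfer}
\PP_s(F_\lambda\cup E_s)-\PP_s(E_s)\ls\PP_t(F_\lambda)-\PP_t(E)\ls\lambda V_\lambda .
\end{equation}
The next lemma is standard; compare \cite{CC} and \cite[Section 4]{Mercier}.

\begin{lem}\label{lemtouch}
Let $\lambda\operatorname{diam}\Omega\ls1$, and let $x\in\overline{F_\lambda}\setminus\overline E$, possibly on $\partial\Omega$.
\begin{enumerate}[i)]
\item We have $\dist(x,E)\ls C(n)V_\lambda^{1/n}$.
\item Let $\psi$ be smooth, with $\psi(x)=0$, $\nabla\psi(x)\ne0$ and $\psi\ls0$ on $F_\lambda$ near $x$. Then $\dv(\nabla\psi/|\nabla\psi|)(x)\ls\lambda$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $B$ be the ball of center $x$ and radius $\dist(x,E)$. Since $t$ is a regular value, $\overline E\cap\partial\Omega=\{g\gs t\}$. So $g<t$ on $B\cap\partial\Omega$, and the contribution of $B$ to $\PP_t$ is the full perimeter in $B$. Hence
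\begin{equation}\label{subsol}
\per(F_\lambda;B)-\per(F_\lambda\setminus A;B)\ls\lambda|A|\qquad\text{for }A\subset F_\lambda,\ A\Subset B.
\end{equation}
With $A=F_\lambda\cap B_r(x)$ and $m(r)=|A|>0$, this gives $\per(A)\ls2m'(r)+\lambda m(r)$ for almost every $r$. By the isoperimetric inequality, $m'\gs c(n)m^{(n-1)/n}$, and i) follows.

For ii), we subtract $|\cdot-x|^4$ from $\psi$ to make the contact strict. Let $A$ be the part of $F_\lambda\cap\{\psi>-\eps\}$ near $x$. It has positive measure and shrinks to $x$ as $\eps\to0$. For almost every small $\eps$, the divergence theorem shows that the left side of \eqref{subsol} is at least $\int_A\dv(\nabla\psi/|\nabla\psi|)$. We divide by $|A|$ and let $\eps\to0$.
\end{proof}

\begin{lem}\label{lemconv}
We have $V_\lambda\to0$ as $\lambda\to0$.
\end{lem}
\begin{proof}
The sets $F_\lambda$ are relatively compact in $L^1$, and each limit is a minimizer $F_0$ for $\lambda=0$. Since $\partial\Omega$ has positive mean curvature, Lemma \ref{lemtouch} ii) shows that $\overline{F_0}\cap\partial\Omega\subset\{g\gs t\}$. By continuity of $u$, $F_0\setminus E_s\Subset\Omega$ for every $s<t$. Then \eqref{transfer} and Theorem \ref{thmmain} give $F_0\subset E_s$. Letting $s\to t$ and using \eqref{lip}, we get $F_0=E$.
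\end{proof}

\subsection{A barrier at the boundary}
Let $d$ be the signed distance to $\partial\Omega$, positive in $\Omega$.

\begin{lem}\label{lembarrier}
There are $d_0>0$ and $C_3$ such that, for every $\eta\in(0,d_0)$ and all $\lambda>0$ small enough (depending on $\eta$),
$$u\gs t-C_3\,\eta\,(V_\lambda+\lambda)\qquad\text{on }F_\lambda\cap\{d\ls\eta\}.$$
\end{lem}
\begin{proof}
Let $M$ be the closure of $\partial E\cap\Omega$. We have $u=t$ on $M$ and $M\cap\partial\Omega=\Gamma$. Since $\Omega$ is convex, $M$ carries an area-minimizing current with boundary $\Gamma$. By Allard's boundary regularity theorem for boundaries lying on a uniformly convex hypersurface \cite{Allard}, $M$ is a smooth manifold with boundary near $\Gamma$. It is transversal to $\partial\Omega$, by Hopf's lemma applied to the affine functions supporting $\Omega$, which are harmonic on $M$.

Let $z$ be the signed distance to a smooth extension of $M$ across $\Gamma$, negative on the side of $E$, and let $Y=\nabla d-(\nabla d\cdot\nabla z)\nabla z$. We have $\Delta z=0$ on $M$. By transversality, there are a neighborhood $\mathcal N$ of $\Gamma$ and constants $c_0,C>0$ such that, in $\mathcal N\cap\overline\Omega$,
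$$\overline E=\{z\ls0\},\qquad\dist(\cdot,M)+|\Delta z|\ls C|z|,\qquad|Y|^2\gs c_0,\qquad|\dv Y|\ls C .$$
Fix $K\gs1$ with $2Kc_0\gs3C+2$. Then fix $d_0\ls1/(2K)$ such that $M\cap\{d\ls2d_0\}\subset\mathcal N$. We set
$$\phi=\eta+d-Kd^2,\qquad\psi_\tau=z-\tau\phi .$$
For $0\ls d\ls d_0$, we have $\eta+d/2\ls\phi\ls2$. At a point of $\mathcal N\cap\{0\ls d\ls d_0\}$ where $\psi_\tau=0$,
\begin{equation}\label{barrier}
\begin{aligned}
\dv\frac{\nabla\psi_\tau}{|\nabla\psi_\tau|}&=\Delta z-\tau\dv\big((1-2Kd)Y\big)+O(\tau^2)\\
&\gs\tau(2Kc_0-3C)+O(\tau^2)\gs\tau,
\end{aligned}
\end{equation}
provided $0<\tau\ls\tau_0$, for some $\tau_0>0$.

Let $S=(\overline{F_\lambda}\setminus\overline E)\cap\{d\ls d_0\}$. Since $u\gs t$ on $\overline E$, we may assume $S\neq\emptyset$. By Lemma \ref{lemtouch} i) and Lemma \ref{lemconv}, the distance to $M$ tends to zero uniformly on $S$ as $\lambda\to0$. So for $\lambda$ small, $S\Subset\mathcal N$ and
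$$0<\tau:=\sup_S\frac z\phi\ls\tau_0 .$$
The supremum is reached at some $x\in S$, because $z=0$ on $\overline S\setminus S$.

If $d(x)<d_0$, then Lemma \ref{lemtouch} ii) and \eqref{barrier} give $\tau\ls\lambda$. If $d(x)=d_0$, then $x$ is close to $M\cap\{d=d_0\}$, which is a compact set of interior regular points. By Proposition \ref{propreg}, we can cover this set with finitely many fixed cylinders in which $F_\lambda\setminus E$ is the region between two graphs as in Section \ref{secgraphs}. In \eqref{moser}, the infimum is at most a constant times $V_\lambda$, so $z(x)\ls C'(V_\lambda+\lambda)$. Moreover, $\phi(x)\gs d_0/2$.

In both cases, $\tau\ls C''(V_\lambda+\lambda)$ with $C''$ independent of $\eta$. On $S\cap\{d\ls\eta\}$ we have $z\ls2\eta\tau$, hence $\dist(\cdot,M)\ls2C\eta\tau$. We conclude because $u$ is Lipschitz and equals $t$ on $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmdir}]
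It remains to prove \eqref{goal}. Fix $\eta\in(0,d_0)$ with $4C_0C_3\eta<1$, and let $\lambda$ be small. We may assume $V_\lambda\gs\lambda$. Set
$$s=t-\frac{V_\lambda}{2C_0},$$
which is close to $t$ by Lemma \ref{lemconv}. By Lemma \ref{lembarrier}, $u>s$ on $F_\lambda\cap\{d\ls\eta\}$, so $F_\lambda\setminus E_s\subset\{d>\eta\}$. By \eqref{lip},
$$|F_\lambda\setminus E_s|\gs V_\lambda-|E_s\setminus E|\gs\frac{V_\lambda}2 .$$
We apply Theorem \ref{thmmain} to the minimal set $E_s$, with $U=\{d>\eta\}$ and the competitor $F_\lambda\cup E_s$. Together with \eqref{transfer}, this gives
$$c\,V_\lambda^2\ls\PP_s(F_\lambda\cup E_s)-\PP_s(E_s)\ls\lambda V_\lambda,$$
where $c>0$ depends only on $\Omega$ and $\eta$. This is \eqref{goal}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Allard} W.~K. Allard, On the first variation of a varifold: boundary behavior, \emph{Ann. of Math.} 101 (1975).
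\bibitem{BG} E.~Bombieri and E.~Giusti, Harnack's inequality for elliptic differential equations on minimal surfaces, \emph{Invent. Math.} 15 (1972).
\bibitem{CC} L.~Caffarelli and A.~C\'ordoba, An elementary regularity theory of minimal surfaces, \emph{Differential Integral Equations} 6 (1993).
\bibitem{CMS} O.~Chodosh, C.~Mantoulidis and F.~Schulze, Generic regularity for minimizing hypersurfaces in dimensions 9 and 10, arXiv:2302.02253.
\bibitem{CL} M.~Cicalese and G.~P. Leonardi, A selection principle for the sharp quantitative isoperimetric inequality, \emph{Arch. Ration. Mech. Anal.} 206 (2012).
\bibitem{DPM} G.~De Philippis and F.~Maggi, Sharp stability inequalities for the Plateau problem, \emph{J. Differential Geom.} 96 (2014).
\bibitem{GT} D.~Gilbarg and N.~S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, Springer, 2001.
\bibitem{HS} R.~Hardt and L.~Simon, Area minimizing hypersurfaces with isolated singularities, \emph{J. Reine Angew. Math.} 362 (1985).
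\bibitem{IM} D.~Inauen and A.~Marchese, Quantitative minimality of strictly stable extremal submanifolds in a flat neighbourhood, \emph{J. Funct. Anal.} 275 (2018).
\bibitem{Liu} Z.~Liu, Stability inequalities for Lawson cones, \emph{Ann. Global Anal. Geom.} 56 (2019).
\bibitem{Maggi} F.~Maggi, \emph{Sets of Finite Perimeter and Geometric Variational Problems}, Cambridge University Press, 2012.
\bibitem{Mercier} G.~Mercier, Continuity results for $TV$-minimizers, arXiv preprint (2016); \emph{Indiana Univ. Math. J.} 67 (2018).
\bibitem{Miranda} M.~Miranda, Un teorema di esistenza e unicit\`a per il problema dell'area minima in $n$ variabili, \emph{Ann. Scuola Norm. Sup. Pisa} 19 (1965).
\bibitem{Niu1} G.~Niu, Strict stability and strict minimality of regular area-minimizing hypercones: a quantitative characterization, arXiv:2608.27398.
\bibitem{Niu2} G.~Niu, A quantitative inequality for general area-minimizing hypercones, arXiv:2609.24958.
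\bibitem{Simon} L.~Simon, A strict maximum principle for area minimizing hypersurfaces, \emph{J. Differential Geom.} 26 (1987).
\bibitem{SWZ} P.~Sternberg, G.~Williams and W.~P. Ziemer, Existence, uniqueness, and regularity for functions of least gradient, \emph{J. Reine Angew. Math.} 430 (1992).
\bibitem{Wang} Z.~Wang, Mean convex smoothing of mean convex cones, \emph{Geom. Funct. Anal.} 34 (2024).
\bibitem{White} B.~White, A strong minimax property of nondegenerate minimal submanifolds, \emph{J. Reine Angew. Math.} 457 (1994).
\end{thebibliography}
\end{document}
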